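# Boundary regularity for the affine Plateau problem in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first boundary value problem for the affine maximal surface equation, in which both $u$ and $Du$ are prescribed, has a unique solution that is smooth up to the boundary, in dimension three as well as in dimension two. The domain is any smooth bounded convex domain, the boundary data come from any smooth uniformly convex function, and any smooth affine mean curvature may be prescribed. The main step is a two-sided boundary estimate for the Hessian determinant.

## §1. Introduction

The affine Plateau problem goes back to Chern [7] and Calabi [5]. Trudinger and Wang [17] proved that it has a maximizer in every dimension, and that in dimension two the maximizer is smooth in the interior. For graphs over a domain $\Omega\subset\mathbf R^n$, it is the variational form of the first boundary value problem

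$$U^{ij}D_{ij}w=f\quad\text{in }\Omega,\qquad w=(\det D^2u)^{-(n+1)/(n+2)},\tag{1.1}$$

$$u=\varphi,\quad Du=D\varphi\quad\text{on }\partial\Omega.\tag{1.2}$$

Here $(U^{ij})$ is the cofactor matrix of $D^2u$, and $f=0$ gives the affine maximal surface equation.

In [17, §9] the authors asked whether the maximizer attains the gradient condition, and whether it is strictly convex in higher dimensions. In [18] they identified its regularity at the boundary as a major open problem. Our main theorem answers these questions for hypersurfaces in $\mathbf R^4$, and also for surfaces in $\mathbf R^3$.

**Theorem 1.1.** *Let $n=2$ or $3$, and let $\Omega\subset\mathbf R^n$ be a bounded convex domain with smooth boundary. Let $\varphi,f\in C^\infty(\overline\Omega)$, with $D^2\varphi>0$ on $\overline\Omega$. Then (1.1), (1.2) has a unique solution $u\in C^\infty(\overline\Omega)$ with $D^2u>0$ on $\overline\Omega$. It satisfies*

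$$C^{-1}I\le D^2u\le CI,\qquad \|u\|_{C^k(\overline\Omega)}\le C_k,\tag{1.3}$$

*where the constants depend only on $\Omega$, $\varphi$, $f$ and $k$.*

No sign or size condition is placed on $f$. By analogy with minimal graphs, one might expect to need affine mean convexity of $\varphi$; see [17, §9] and [11]. The theorem shows that no such condition is needed.

Put $\theta=1/(n+2)$, and extend $\varphi$ to a smooth function on $\mathbf R^n$ with $C^{-1}I\le D^2\varphi\le CI$. The solution in Theorem 1.1 is the variational one.

**Theorem 1.2.** *Under the same hypotheses, $u$ is the unique maximizer of*

$$J[\tilde u]=\int_\Omega(\det\partial^2\tilde u)^\theta-\theta\int_\Omega f\tilde u$$

*among convex functions $\tilde u$ on $\mathbf R^n$ that equal $\varphi$ outside $\Omega$. Here $\partial^2\tilde u$ is the almost everywhere Hessian.*

Global regularity is known in all dimensions for the second boundary value problem, where $u$ and $w$ are prescribed [18, 6, 10]. There the boundary values of $\det D^2u$ are given, and the boundary theory of the Monge–Ampère equation [18, 15] applies. In (1.2) they are unknown, and bounding them is the main difficulty.

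Zhou [19] proved interior regularity for the first boundary value problem for Abreu's equation in the plane. The related Bernstein problem was solved for $n=2$ in [16], and for $3\le n\le9$ in the recent preprint [13]; a counterexample for $n=10$ is given in [14]. We do not use these results.

Our estimates come from the maximum principle, applied to auxiliary functions of $x$, $u$, $Du$ and $\det D^2u$. Such functions were used for interior estimates in [16], and for the biharmonic equation by Miranda [12]. The choices made here are guided by a linear fact, related to Duffin's reflection formula [8]: if $v$ is biharmonic in a half space, then $\Delta v-2v_n/x_n$ and $x_n\Delta(v/x_n)$ satisfy second order equations.

Nonlinear versions of these two quantities give a lower bound for the determinant and a sharp inequality near the boundary. The upper bound is harder. Our auxiliary function for it works only where $u$ satisfies a doubling condition in the normal direction, with the explicit constant $2/9$. We prove that condition by a separate comparison argument for the Legendre transform. This is where the dimension is restricted. **The case $n\ge4$ is not settled here.**

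Section 2 contains notation and elementary estimates. The lower bound for the determinant is proved in Section 3, the doubling estimate in Section 4, and the upper bound in Section 5. Section 6 gives the estimates for second and higher derivatives, and Section 7 completes the proofs of the theorems.

## §2. Preliminaries

In Sections 2–6, $n\in\{2,3\}$ and $u\in C^\infty(\overline\Omega)$ is a solution of (1.1), (1.2) with $D^2u>0$ on $\overline\Omega$. Constants and the symbols $O$, $o$ depend only on the data, unless we say "for fixed $u$".

Extend $u$ by $\varphi$ outside $\Omega$. The extension is $C^{1,1}$ and strictly convex. Hence $Du(\Omega)=D\varphi(\Omega)$, and $|u|+|Du|\le C$ in $\Omega$.

Write $d=\det D^2u$ and $\lambda=\log d$, and let $(u^{ij})$ be the inverse of $D^2u$. Set

$$\langle\nabla g,\nabla h\rangle=u^{ij}g_ih_j,\qquad Lh=u^{ij}h_{ij},\qquad L^*h=Lh-\langle\nabla\lambda,\nabla h\rangle,$$

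and $|\nabla h|^2=\langle\nabla h,\nabla h\rangle$. Then

$$Lx_k=L^*u_k=0,\qquad Lu=L^*(x\cdot Du-u)=n,\qquad \langle\nabla h,\nabla u_k\rangle=h_k.\tag{2.1}$$

Equation (1.1) reads

$$L\lambda=(1-\theta)|\nabla\lambda|^2-\frac{f\,d^{-\theta}}{1-\theta}.$$

For a smooth function $\Lambda$, put $T=L\Lambda-(1-\theta)|\nabla\Lambda|^2$. Then

$$\begin{aligned}T&\ge-Cd^{-\theta}&&\text{at a local maximum of }\lambda-\Lambda,\\ T&\le Cd^{-\theta}&&\text{at a local minimum of }\lambda-\Lambda.\end{aligned}\tag{2.2}$$

At such a point $\nabla\lambda=\nabla\Lambda$. So if $\Lambda=\Lambda_1+\Lambda_2$, then

$$T=L\Lambda_1-(1-\theta)|\nabla\Lambda_1|^2+L^*\Lambda_2+\theta|\nabla\Lambda_2|^2-(1-2\theta)\langle\nabla\Lambda_1,\nabla\Lambda_2\rangle.\tag{2.3}$$

Given $z\in\partial\Omega$, make a unimodular affine change of variables and subtract an affine function from $u$ and $\varphi$, so that

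$$z=0,\quad\Omega\subset\{x_n>0\},\quad\varphi(0)=0,\quad D\varphi(0)=0,\quad\varphi_{ij}(0)=\delta_{ij}\ \ (i<n,\ j\le n).$$

We call these coordinates *adapted at $z$*. They have uniformly bounded distortion, and they preserve $d$ and the equation. We write $x'=(x_1,\dots,x_{n-1})$, $D'=D_{x'}$ and $I'=\operatorname{diag}(1,\dots,1,0)$. Near $0$ the boundary is a convex graph $x_n=\varrho(x')$. By (1.2),

$$D^2u(0)=\operatorname{diag}(1,\dots,1,d(0)).$$

In adapted coordinates we set $a=u$ and $b=x\cdot Du-u$. In arbitrary coordinates these are the nonnegative functions

$$a_z(x)=u(x)-\varphi(z)-D\varphi(z)\cdot(x-z),\qquad b_z(x)=\varphi(z)-u(x)-Du(x)\cdot(z-x).$$

**Lemma 2.1.** *There is a constant $K$ such that, in adapted coordinates at any boundary point,*

$$|x'|^2\le Ka,\quad|D'u|^2\le Kb,\quad b\le K(a+x_n),\quad u_n\ge-Kb\quad\text{in }\Omega,\tag{2.4}$$

$$x_n\le\tfrac12Ka,\qquad|u_n|\le\tfrac12Kb\quad\text{on }\partial\Omega.\tag{2.5}$$

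*Proof.* On $\partial\Omega$, both $a$ and $b$ are comparable to $|x|^2$, while $x_n$ and $u_n=\varphi_n$ are $O(|x|^2)$. This gives (2.5).

We have $u=\varphi$ in $\{x_n\le0\}$. The tangent plane at $(\epsilon x',0)$ gives $u(x)\ge(\epsilon-C\epsilon^2)|x'|^2$, which is the first inequality in (2.4). For $y_n\le0$,

$$b\ge y\cdot Du-\varphi(y)\ge y\cdot Du-C|y|^2.$$

Hence $b\ge c|D'u|^2$, and $b\ge c|Du|^2$ if $u_n<0$.

Next, $Du(x)=D\varphi(y)$ for some $y\in\Omega$ with $|y|\le C|Du(x)|$, and $\varphi_n(y)\ge-C|y|^2$. So $u_n\ge-Cb$.

Finally, $u-\varphi$ is Lipschitz and vanishes on $\{x_n=0\}$. By convexity, $b\le u(2x)\le C(|x'|^2+x_n)\le C(a+x_n)$. $\square$

## §3. Lower bound for the determinant

We work in adapted coordinates at an arbitrary boundary point.

**Lemma 3.1.** *In $\Omega\cap\{2Ka\le x_n\}$ we have $d\,x_n^2\le Cb$.*

*Proof.* In $\Omega\cap\{\chi>0\}$ consider $R=dg^2/h$, where

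$$\chi=x_n-Ka,\qquad g=\chi^2/x_n,\qquad h=b-\frac{|D'u|^2}{2K}\ge\frac b2.$$

By (2.5), the closure of this set meets $\partial\Omega$ only at $0$. Taylor expansion gives $\limsup_{x\to0}R\le4$. Also $R=0$ on the rest of the boundary of the set. So either $R\le4$, or $R$ has an interior maximum larger than $4$.

At such a maximum, apply (2.3) with $\Lambda_1=-2\log g$ and $\Lambda_2=\log h$:

$$T=-\frac{2Lg}{g}+\frac{L^*h}{h}-(2-4\theta)\big|\nabla\log g-\tfrac12\nabla\log h\big|^2-\tfrac12|\nabla\log h|^2.$$

Since $g$ is a convex function of $(x_n,a)$, we have $-Lg/g\le2nK/\chi$. By (2.1),

$$L^*h=n-K^{-1}\sum_{i<n}u_{ii},\qquad|\nabla h|^2=u_{ij}\xi_i\xi_j,\qquad\xi=(x'-D'u/K,\ x_n).$$

The matrix $I'/K+\xi\otimes\xi/(2h)$ has determinant $K^{1-n}x_n^2/(2h)$. The arithmetic–geometric mean inequality and (2.2) therefore give

$$c\,(d\,x_n^2/h)^{1/n}\le n+Ch/\chi+Chd^{-\theta}.$$

Here $h\le Cx_n$ by (2.4), and $d\ge ch$ because $R>4$. So the right side is at most $Cx_n/\chi$. It follows that $R\le C(\chi/x_n)^{4-n}\le C$. Since $g\ge x_n/4$ where $2Ka\le x_n$, the lemma follows. $\square$

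**Lemma 3.2.** *We have $d\ge c$ in $\overline\Omega$.*

*Proof.* We first bound $\mu=d(0)$ from below, and may assume $\mu\le1$. For a large constant $A$, put

$$\chi=x_n-2Ka,\qquad h=u_n+2Kb\ge Kb,\qquad G=e^{A\chi}-1,\qquad H=1-e^{-Ah}.$$

Consider $R=dG^2/H^2$ in $\Omega\cap\{\chi>0\}$.

On $\partial\Omega$ we have $\chi\le0\le h$. Also $\chi_n(0)=1$ and $h_n(0)=\mu$. Hence $\limsup_{x\to0}R\le1/\mu$. Along the $x_n$-axis, for fixed $u$,

$$\log R=-\log\mu+\Big[\sum_{i<n}u_{iin}(0)+(A-2K)(1+\mu)\Big]x_n+O(x_n^2).$$

The terms containing $u_{nnn}$ have cancelled. Differentiating $u_n=\varphi_n$ twice along the boundary gives $|u_{iin}(0)|\le C$ for $i<n$. So for large $A$ the bracket is positive, and $R$ has an interior maximum larger than $1/\mu$.

At that point, Lemma 3.1 gives $h^2\le C_A\mu b$. Hence $b\le h/K\le C_A\mu$, and $|Du|$ is small by (2.4). If $\mu$ is small enough in terms of $A$, then $Ah\le\frac12$, $d\ge h^2$, and

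$$\gamma_0:=\langle\nabla\chi,\nabla h\rangle=1+2Kx_n-2Ku_n-4K^2x\cdot Du\ge\tfrac12.$$

Put $\kappa=1-2\theta\ge\frac12$, $s_1=(1-e^{-A\chi})/A$ and $s_2=(e^{Ah}-1)/A$. Then $As_1\le1$, $As_2\le1$ and $s_2\le2h$. Formula (2.3), with $\Lambda_1=-2\log G$ and $\Lambda_2=2\log H$, gives

$$-\frac T2=\frac{A|\nabla\chi|^2-2nK}{s_1}+\frac{A|\nabla h|^2-2nK}{s_2}+\kappa\Big|\frac{\nabla\chi}{s_1}-\frac{\nabla h}{s_2}\Big|^2.$$

Since $|\nabla\chi||\nabla h|\ge\gamma_0$,

$$\begin{aligned}-\frac T2&\ge\frac{2\gamma_0}{s_1s_2}\Big[\sqrt{(\kappa+As_1)(\kappa+As_2)}-\kappa\Big]-2nK\Big(\frac1{s_1}+\frac1{s_2}\Big)\\&\ge\Big(\frac A4-2nK\Big)\Big(\frac1{s_1}+\frac1{s_2}\Big).\end{aligned}$$

On the other hand, (2.2) gives $-T\le Ch^{-2\theta}\le C/s_2$, with $C$ independent of $A$. Fixing $A$ large, we get a contradiction if $\mu$ is small. Thus $d\ge c$ on $\partial\Omega$.

For the interior we follow [18, Lemma 7.2]. At an interior maximum of $\log w+\epsilon|x|^2$, with $\epsilon$ small,

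$$0\ge fd^{-\theta}+\epsilon\sum u^{ii}\ge-Cd^{-\theta}+n\epsilon d^{-1/n}.$$

Since $\theta<1/n$, this bounds $w$ from above. $\square$

By Lemma 3.2, the section $\{a<h\}\subset\mathbf R^n$ has volume at most $Ch^{n/2}$. It contains a half ball of radius $c\sqrt h$ in $\{x_n\le0\}$, so its diameter is at most $C\sqrt h$. Let $u^*$ be the Legendre transform of $u$. In adapted coordinates we obtain

$$u(x)\ge c|x|^2,\qquad u^*(P)\le C|P|^2\qquad(x,P\in\mathbf R^n).\tag{3.1}$$

Let $N(z)$ be the vector $e_n$ of the coordinates adapted at $z$. This is a smooth transversal field on $\partial\Omega$. Each point of $\Omega$ near the boundary can be written uniquely as $x=z+tN(z)$, and we call $z$ its *foot*. In coordinates adapted at the foot, put

$$v=u(x),\qquad p=u_n(x),\qquad q=D'u(x).$$

Then $b_z=tp-v$. By (2.4) and (3.1),

$$ct^2\le v\le tp,\qquad|q|^2\le Ktp\le Cp^2.\tag{3.2}$$

**Lemma 3.3.** *There are $\alpha_1,\delta>0$ such that $p\le Ct^{\alpha_1}$ for $0<t<\delta$.*

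*Proof.* Let $h=u_n-Kb$, and consider $R=h\,d^{-\theta}x_n^{-\theta/(1-\theta)}$ in $\Omega\cap\{h>0,\ x_n<\delta\}$. By (2.5), the closure of this set meets $\partial\Omega$ only at $0$. For fixed $u$ we have $h=O(x_n)$ in the set, so $R\to0$ at the origin.

At an interior maximum, apply (2.3) with $\Lambda_1=-(1-\theta)^{-1}\log x_n$ and $\Lambda_2=\theta^{-1}\log h$:

$$T=\frac1{\theta h}\Big[\frac{(1-2\theta)(1-Kx_n)}{(1-\theta)x_n}-nK\Big]\ge\frac c\delta.$$

For small $\delta$ this contradicts (2.2). So the maximum is attained on $\{x_n=\delta\}$, and $R\le C$ by Lemma 3.2.

On the $x_n$-axis we have $b\le tp$, so $h\ge p/2$ and $p\le Cd^\theta t^{\theta/(1-\theta)}$. As long as $2Kv\le t$, Lemma 3.1 gives $d\le Cp/t$. Hence

$$v/t\le p\le Ct^{\alpha_1},\qquad\alpha_1=\theta^2/(1-\theta)^2.$$

By continuity in $t$, the condition $2Kv\le t$ persists for $t<\delta$, after decreasing $\delta$. $\square$

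## §4. A doubling estimate at the boundary

Define

$$v^*(x)=\min_{\zeta\in\partial\Omega}b_\zeta(x).$$

Then $0<v^*\le tp-v$.

**Lemma 4.1.** *Let $t(x)$ be small, and let $z_0$ attain the minimum defining $v^*(x)$. In coordinates adapted at $z_0$, at the point $x$,*

$$D'u=0,\quad u_n=p(1+O(p)),\quad x_n=t(1+O(p)),\quad|x'|^2\le Ctp,$$

$$a=v+\tfrac12|x'|^2+o(tp).$$

*Proof.* In coordinates adapted at the foot $z$, for $\zeta\in\partial\Omega$,

$$b_\zeta-b_z=\varphi(\zeta)-q\cdot\zeta'-p\zeta_n\ge c|\zeta|^2-|q||\zeta|.$$

Hence $r=|z-z_0|$ satisfies $r^2\le C|q|^2\le Ctp\le Cp^2$.

Now use coordinates adapted at $z_0$. Minimality gives $D'u(x)=0$. We also have

$$z_n=O(r^2),\quad N(z)=e_n+O(r),\quad\varphi(z)=\tfrac12|z'|^2+O(r^3),\quad D\varphi(z)=(z',0)+O(r^2).$$

The remaining claims follow by substituting these into

$$x=z+tN(z),\qquad p=N(z)\cdot(Du(x)-D\varphi(z)),\qquad u(x)=v+\varphi(z)+tD\varphi(z)\cdot N(z),$$

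and using $|Du(x)-D\varphi(z)|\le Cp$. $\square$

We next sharpen Lemma 3.1.

**Lemma 4.2.** *There are $\alpha_2\in(0,\alpha_1]$ and $\delta>0$ such that*

$$d\,t^2\le2(1+Ct^{\alpha_2})\,v^*\qquad\text{for }0<t<\delta.\tag{4.1}$$

*Proof.* Let $x_n^\zeta$ be the last coordinate adapted at $\zeta$, and put

$$g=\max_{\zeta\in\partial\Omega}\,(x_n^\zeta-K_1a_\zeta).$$

We have $x_n^\zeta\le t+C|x-\zeta|^2$. So by (3.1) we can fix $K_1$ large enough that $g\le t$. Taking $\zeta$ to be the foot gives $g\ge t(1-K_1p)$.

Let $F=\log(dg^2/2v^*)$. By Lemma 4.1 and Lemma 3.1, applied at $z_0$, we have $F\le C_1$ for small $t$, with $C_1\ge1$. For fixed $u$, Taylor expansion at the foot gives $q=O(t^2)$ and $v^*=\frac12d(z)t^2+O(t^3)$. Hence $F\to0$ at $\partial\Omega$.

Put $M=2C_1\delta^{-\alpha_2}$. For $t\le\delta$,

$$C_1(t/\delta)^{\alpha_2}\le Mg^{\alpha_2}\le2C_1.$$

We claim that $F\le Mg^{\alpha_2}$ there, for suitable $\alpha_2$ and $\delta$. If not, $F-Mg^{\alpha_2}$ has a positive maximum at a point $x_0$ with $0<t<\delta$. Write $\epsilon=\alpha_2Mg^{\alpha_2}(x_0)$. This is at most $2\alpha_2C_1$, which we take to be small.

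Use coordinates adapted at a minimizing point $z_0$ for $x_0$. We replace $g$ and $v^*$ by smooth functions that agree with them at $x_0$:

* Replace $g$ by a function $x_n^\zeta-K_1a_\zeta$ attaining the maximum at $x_0$. Then $Lg=-nK_1$.
* Replace $v^*$ by $h=b_{\zeta(x)}(x)\ge v^*$, where $\zeta(x)=(D'u(x),\varrho(D'u(x)))$.

Since $2\log g-Mg^{\alpha_2}$ is increasing in $g$, the point $x_0$ remains a local maximum. We have

$$h=b-\tfrac12|D'u|^2-u_n\varrho(D'u)+O(|D'u|^3),$$

with $D^2\varrho\ge0$ and $u_n(x_0)>0$. So at $x_0$,

$$L^*h\le n-\sum_{i<n}u_{ii},\qquad|\nabla h|^2=u_{ij}x_ix_j.$$

Apply (2.3) with $\Lambda_1=-2\log g+Mg^{\alpha_2}$ and $\Lambda_2=\log h$:

$$\begin{aligned}T&=\frac{(2-\epsilon)nK_1}g+\frac{L^*h}h-(2-4\theta+O(\epsilon))|\nabla\log g|^2\\&\quad+(1-2\theta)(2-\epsilon)\langle\nabla\log g,\nabla\log h\rangle-(1-\theta)|\nabla\log h|^2\\&\le\frac Cg+\frac{L^*h}h-\big(\tfrac12-C\epsilon\big)|\nabla\log h|^2.\end{aligned}$$

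Multiply by $h\le tp$. By (2.2) and the arithmetic–geometric mean inequality,

$$\Big[(1-2C\epsilon)\frac{d\,x_n^2}{2h}\Big]^{1/n}\le1+Cp.$$

Since $x_n=g(1+O(p))$, we obtain

$$Mg^{\alpha_2}<F\le C_2\big(\alpha_2Mg^{\alpha_2}+t^{\alpha_1}\big),$$

where $C_2$ is independent of $\alpha_2$ and $\delta$. Choose $\alpha_2$ with $C_2\alpha_2\le\frac12$, and then $\delta$ with $C_2\delta^{\alpha_1}<C_1/2$. This is a contradiction, so the claim holds, and (4.1) follows. $\square$

The precise constant in (4.1) now yields the doubling estimate.

**Lemma 4.3.** *There is $\delta>0$ such that $v\ge\frac29tp$ for $0<t<\delta$.*

*Proof.* We first construct a function of one variable. Let

$$c_0=\int_0^1Y^{-1/2}e^{-(1-Y)(3-Y)/4}\,dY=2e^{-3/4}\int_0^1e^{s^2-s^4/4}\,ds.$$

The polynomial $\Pi(\tau)=1+\tau+\frac{\tau^2}4-\frac{\tau^3}{12}-\frac{\tau^4}{16}$ satisfies

$$\big(1-\tfrac\tau2\big)\Pi-\Pi'=\tfrac{\tau^3}{24}-\tfrac{\tau^4}{48}+\tfrac{\tau^5}{32}\ge0\quad\text{on }[0,1].$$

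So $\Pi\le e^{\tau-\tau^2/4}$ there, and

$$c_0\ge2e^{-3/4}\big(1+\tfrac13+\tfrac1{20}-\tfrac1{84}-\tfrac1{144}\big)>2(0.4723)(1.3644)>\tfrac97.$$

We can therefore fix $\gamma<1$ and $\eta>0$ such that

$$c_1:=\int_\eta^1Y^{-\gamma/2}e^{-\gamma(1-Y)(3-Y)/4}\,dY>\tfrac97.$$

Let $Y$ solve $Y'=c_1Y^{\gamma/2}e^{\gamma(1-Y)(3-Y)/4}$ with $Y(0)=\eta$. On $[0,1]$ it satisfies

$$Y'\ge c>0,\qquad Y(1)=1,\qquad Y'(1)=c_1,\qquad2YY''=\gamma(1-Y)^2Y'^2.\tag{4.2}$$

Fix a point $x$ with $t$ small, and use coordinates adapted at a minimizing point $z_0$. By Lemma 4.1, $Du(x)=p_0e_n$ with $p_0>0$ small. Put $b_0=u^*(p_0e_n)>0$. On the cylinder

$$\Sigma=\{|P'|\le r_0,\ 0\le P_n\le p_0\}$$

consider the functions

$$V_\Theta(P)=\Theta b_0Y+\frac{|P'|^2}{2(1-Y)},\qquad Y=Y(P_n/p_0).$$

On the top of $\Sigma$, the last term is defined to be $0$ at $p_0e_n$ and $+\infty$ elsewhere. Then $V_\Theta$ is lower semicontinuous.

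We claim that $u^*\le V_1$ in $\Sigma$. Otherwise, for some $\Theta>1$, we have $u^*\le V_\Theta$ with equality at a point $P$ with $P_n<p_0$.

We locate this point. Let $\zeta=(P',\varrho(P'))$. By (3.1), applied at $\zeta$,

$$u^*(P)-\tfrac12|P'|^2+O(|P||P'|^2)=u^*(P)-\zeta\cdot P+\varphi(\zeta)\le C(P_n^2+|P'|^4).\tag{4.3}$$

On the other hand, $V_\Theta\ge\eta b_0+\frac12(1+\eta)|P'|^2$. Fix $r_0$ small in terms of $\eta$. Then (4.3) forces $P_n>0$ and $|P'|\le CP_n$. For small $p_0$, the point $P$ therefore lies in the interior of $\Sigma$ and in $D\varphi(\Omega)$.

Hence $P=Du(\bar x)$ for some $\bar x\in\Omega$, and $\bar x=DV_\Theta(P)$. That is,

$$\bar x'=\frac{P'}{1-Y},\qquad\bar x_n=\frac{Y'Z}{p_0},\qquad\text{where }Z=\Theta b_0+\tfrac12|\bar x'|^2.$$

Thus $|\bar x'|^2\le Cp_0\bar x_n$. Also $|\bar x|\le C|P|\le Cp_0$ by (3.1). It follows that $t(\bar x)=(1+o(1))\bar x_n$ as $p_0\to0$. The middle expression in (4.3) is $b_\zeta(\bar x)$. Since $Y\ge\eta$,

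$$v^*(\bar x)\le\Theta b_0Y+\frac{Y|P'|^2}{2(1-Y)}+Cp_0|P'|^2\le(1+o(1))YZ.$$

Lemma 4.2 now gives

$$\det D^2u^*(P)=\frac1{d(\bar x)}\ge(1-o(1))\frac{\bar x_n^2}{2YZ}.$$

But $0<D^2u^*\le D^2V_\Theta$ at $P$. By (4.2) and $n\le3$,

$$\det D^2V_\Theta=\frac{Y''Z}{p_0^2(1-Y)^{n-1}}=\gamma(1-Y)^{3-n}\frac{\bar x_n^2}{2YZ}\le\gamma\,\frac{\bar x_n^2}{2YZ}.$$

Since $\gamma<1$, this is a contradiction for small $t$. The claim is proved.

Evaluate $u^*\le V_1$ at $P=(\tau c_1x',(1-\tau)p_0)$, and let $\tau\downarrow0$. Since $Du^*(p_0e_n)=x$, we get

$$p_0x_n\ge c_1\big(b_0+\tfrac12|x'|^2\big).$$

As $a=p_0x_n-b_0$, this says that $a-\frac12|x'|^2\ge(1-1/c_1)p_0x_n$. By Lemma 4.1,

$$v\ge(1-1/c_1-o(1))\,tp.$$

Finally, $1-1/c_1>2/9$. $\square$

## §5. Upper bound for the determinant

The auxiliary function is built from

$$W(t,v,p)=\frac{t^2v^n}{(nv+tp)^{n+1}}.$$

It has two useful properties: $W^{-1/(n+1)}$ is affine in $p$, and $W$ is homogeneous of degree one in $(t,v)$.

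Write $W(t,v,1)=t\,\omega(v/t)$, where $\omega(\sigma)=\sigma^n(1+n\sigma)^{-n-1}$. Define

$$\ell=\frac{\omega'}\omega=\frac{n(1-\sigma)}{\sigma(1+n\sigma)},\qquad S=-\frac{\omega''}\omega=\frac{n(4n\sigma-2n\sigma^2-n+1)}{\sigma^2(1+n\sigma)^2},$$

$$\Gamma=\ell+\frac{2(n+1)(1-\sigma)}{(1+n\sigma)^2}-\frac{1+(1-\sigma)\ell}{1+n\sigma}=\frac{n^2+3n+1-(n^2+4n+2)\sigma}{(1+n\sigma)^2}.$$

For $n=2,3$ we have $S>0$ and $\ell\ge0$ on $[\frac29,1]$, and $\Gamma<0$ on $[\frac56,1]$. At $\sigma=\frac12$,

$$\ell=\Gamma=\frac S4=\frac{2n}{n+2}.\tag{5.1}$$

**Lemma 5.1.** *For $\frac29\le\sigma\le\frac56$,*

$$\big(\tfrac12(1-\sigma)S\,\ell^{\,n-1}\big)^{1/n}\ge\Gamma,\tag{5.2}$$

*with equality only at $\sigma=\frac12$.*

*Proof.* Let $\Delta=\frac12(1-\sigma)S\ell^{n-1}-\Gamma^n$. It suffices to show that $\Delta>0$ for $\sigma\ne\frac12$.

For $n=2$,

$$\sigma^3(1+2\sigma)^4\Delta=(2\sigma-1)^2(-2+8\sigma+38\sigma^2-53\sigma^3).$$

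The cubic factor is positive at $\frac29$ and at $\frac56$. Its only critical point on the positive axis is a maximum. So it is positive between these two values.

For $n=3$,

$$\begin{aligned}\sigma^4(1+3\sigma)^6\Delta&=27(1-\sigma)^3(6\sigma-3\sigma^2-1)(1+3\sigma)^2-\sigma^4(19-23\sigma)^3\\&=(2\sigma-1)^2(-27-27\sigma+567\sigma^2+1431\sigma^3-5104\sigma^4+3224\sigma^5).\end{aligned}$$

Put $\tau=2\sigma-1\in[-\frac59,\frac23]$. Eight times the last factor equals

$$\Pi(\tau)=(495-1825\tau^2+1478\tau^4)+\tau\,(275-717\tau^2+806\tau^4).$$

The second bracket always exceeds $115$. The first is positive on $[0,\frac35]$ and exceeds $-25$ on $[\frac35,\frac23]$. So $\Pi>0$ on $[0,\frac23]$.

For $0\le s\le\frac59$,

$$\Pi'(-s)=275+s(3650-2151s-5912s^2)+4030s^4>0.$$

Since $\Pi(-\frac59)=1880/9^5>0$, we also have $\Pi>0$ on $[-\frac59,0]$. $\square$

**Theorem 5.2.** *We have $d\le C$ in $\overline\Omega$, and $v\le Ct^2$ near $\partial\Omega$.*

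*Proof.* Let $\alpha=\alpha_2/3$. In $\{0<t\le\delta\}$ consider

$$Q=\frac w{\widetilde W},\qquad\widetilde W=W(t,v,p)\exp(v^\alpha-t^\alpha).$$

For fixed $u$, as $t\to0$,

$$Q=2^{-1}(n+2)^{n+1}\,d(z)^\theta\,\big(1+t^\alpha+O(t^{2\alpha})\big).\tag{5.3}$$

So $Q$ extends continuously to $\partial\Omega$, and its maximum is not attained there. We show that for small $\delta$ it is not attained in $\{0<t<\delta\}$ either.

Suppose that it is. Then $\lambda-\Lambda$ has a local minimum there, where $\Lambda=-(1-\theta)^{-1}\log\widetilde W$. Use coordinates adapted at the foot of this point, and write

$$s=tp,\qquad\sigma=v/s\in[\tfrac29,1],\qquad\epsilon=\alpha t^\alpha,\qquad\epsilon'=\alpha v^\alpha.$$

By (3.2) and Lemma 3.3, as $\delta\to0$,

$$t^{\alpha_2}=o(\epsilon'),\qquad\epsilon'=o(\epsilon).\tag{5.4}$$

*Step 1. Normalization.* Let $z(x)$ denote the foot, and put

$$\psi(x)=\varphi(z(x))+D\varphi(z(x))\cdot(x-z(x)).$$

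Since $D^2\varphi(z)N(z)$ is normal to $\partial\Omega$, we have $D\psi=D\varphi(z(x))$. Thus, with $N=N(z(x))$,

$$v=u-\psi,\qquad p=N\cdot(Du-D\psi).$$

At the point under consideration,

$$Dt=e_n+O(t),\quad D^2t=O(1),\quad Dv=(q,p),\quad D^2\psi=I'+O(t),\quad D^2\psi\,e_n=0.$$

Consequently $Dp=Du_n+\pi$, where $\pi=(DN)^T(q,p)=O(p)$. Moreover,

$$Lp=\langle\nabla\lambda,\nabla u_n\rangle+2\operatorname{div}N+u^{ij}m_{ij},\qquad|m_{ij}|\le C.$$

Now divide $x'$ by $\sqrt s$, $x_n$ by $t$ and $u$ by $s$. Divide the functions $t$, $v$, $p$ by the values of $t$, $s$, $p$ at the point. Let $H$ be the Hessian of the rescaled $u$, and let $\hat q=q/\sqrt s$, so that $|\hat q|^2\le K$. Lemma 4.2 gives

$$\det H=d\,t/p\le2(1-\sigma)(1+Ct^{\alpha_2}).\tag{5.5}$$

By (3.2), $t+\sqrt s\le Cp$. Hence, in the rescaled variables, the following hold at the point $(t,v,p)=(1,\sigma,1)$:

$$Dt=e_n,\quad Lt=0,\quad Dv=(\hat q,1),\quad Lv=n-\sum_{i<n}H^{ii},$$

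$$Dp=Du_n,\quad Lp=\langle\nabla\Lambda,\nabla u_n\rangle,$$

up to errors of the following kind. In the gradients, the errors are vectors of size $O(t^{\alpha_1})$. In $Lt$, $Lv$ and $Lp$, they have the form $H^{ij}O(t^{\alpha_1})+O(t^{\alpha_1})$.

*Step 2. The expression for $T$.* Expand $T=L\Lambda-(1-\theta)|\nabla\Lambda|^2$ by the chain rule. The coefficient of $|\nabla u_n|^2$ is exactly $\Lambda_{pp}+\theta\Lambda_p^2$. It vanishes because $e^{\theta\Lambda}$ is affine in $p$. Every other product with $\nabla u_n$ is evaluated by (2.1) and does not involve $H$. Therefore

$$(1-\theta)\,sT=H^{ij}A_{ij}+B.\tag{5.6}$$

Put $\mathcal D=\partial_t+\partial_v$, and regard $dt=dx_n$ and $dv=dx_n+\hat q\cdot dx'$ as linear forms. Up to errors $O(t^{\alpha_1})$,

$$A=-\frac{\widetilde W_{tt}\,dt^2+2\widetilde W_{tv}\,dt\,dv+\widetilde W_{vv}\,dv^2}{\widetilde W}+\frac{\widetilde W_v}{\widetilde W}\,I',$$

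$$B=-n\frac{\widetilde W_v}{\widetilde W}+(1-\theta)\big[2\mathcal D\Lambda_p-(1-2\theta)\Lambda_p\mathcal D\Lambda\big].$$

Let $\xi=dv-\sigma\,dt=(1-\sigma)\,dx_n+\hat q\cdot dx'$. In the variables $(t,v)$, the differential of $\log W$ is $dt+\ell\xi$, and the Hessian of $W$ is $-WS\xi^2$. Also

$$\Lambda_p=\frac{n+2}{1+n\sigma},\qquad\mathcal D\Lambda_p=-\frac{n(n+2)(1-\sigma)}{(1+n\sigma)^2},$$

$$(1-\theta)\mathcal D\Lambda=-1-(1-\sigma)\ell+\epsilon-\epsilon'/\sigma.$$

Using (5.4), we obtain

$$A=S\xi^2+\Big(\ell+\frac{\epsilon'}\sigma\Big)I'+\epsilon\big[(1+\alpha)\,dt^2+2\ell\,\xi\,dt\big]+o(\epsilon)(dt^2+\xi^2)+O(t^{\alpha_1}),\tag{5.7}$$

$$B=-n\Gamma-\frac{n\epsilon}{1+n\sigma}+o(\epsilon).\tag{5.8}$$

*Step 3. Positivity.* We claim that (5.6) is at least $c\epsilon$ when $\delta$ is small.

Suppose first that $\sigma\ge\frac56$. By (5.4) and (5.7),

$$A\ge\tfrac12S\xi^2+\tfrac12\epsilon\,dx_n^2+\epsilon'I'-Ct^{\alpha_1}I\ge0.$$

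Since $\Gamma\le-c$, we have $B\ge c$, and the claim holds.

Suppose next that $\frac29\le\sigma\le\frac56$. Then $A_0=S\xi^2+\ell I'$ is uniformly positive definite, and $\det A_0=S(1-\sigma)^2\ell^{n-1}$. By (5.5) and the arithmetic–geometric mean inequality,

$$H^{ij}A_{ij}+B\ge n\Big(\frac{\det A}{2(1-\sigma)}\Big)^{1/n}+B-Ct^{\alpha_2}=m_0(\sigma)+\epsilon\,m_1(\sigma,\hat q)+o(\epsilon).$$

Here $m_1$ is continuous, and $m_0$ is $n$ times the difference of the two sides of (5.2). By Lemma 5.1, $m_0\ge0$, and $m_0$ vanishes only at $\sigma=\frac12$.

At $\sigma=\frac12$, (5.1) gives $A_0=\ell(4\xi^2+I')$. For the inner product in which $2\xi,dx_1,\dots,dx_{n-1}$ are orthonormal, we have $|dt|^2=1+4|\hat q|^2$ and $\xi\cdot dt=\frac12$. Hence, by (5.7) and (5.8),

$$m_1(\tfrac12,\hat q)=(1+\alpha)(1+4|\hat q|^2)+\ell-\frac{2n}{n+2}\ge1.$$

So $m_1\ge\frac12$ for $\sigma$ near $\frac12$, and $m_0\ge c$ for the remaining $\sigma$. This proves the claim.

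*Step 4. Conclusion.* By (2.2) and Lemma 3.2, $sT\le Cs\le Ct$. This contradicts Step 3 when $\delta$ is small.

The maximum of $Q$ is therefore attained on $\{t=\delta\}$. There $Q\le C$, by Lemmas 3.2 and 4.3. By (5.3), $d\le C$ on $\partial\Omega$.

As in [18, Lemma 7.2], at an interior minimum of $\log w-u$ we have $0\le fd^{-\theta}-n$. Hence $d\le C$ in $\Omega$. The bound $Q\le C$ then gives $v\le Ct^2$. $\square$

## §6. Second and higher derivative estimates

Since $\psi\le\varphi$, we have $u-\varphi\le v\le Ct^2$ near the boundary. Together with (3.1), this gives

$$c|x-z|^2\le a_z(x)\le C|x-z|^2\qquad(z\in\partial\Omega,\ x\in\mathbf R^n).$$

Let $x\in\Omega$, put $r=\operatorname{dist}(x,\partial\Omega)$, and rescale by $r$ about a nearest boundary point. The rescaled function lies between two fixed paraboloids, and its Hessian determinant lies between two positive constants. By Caffarelli's localization theorem [2], it has a section of definite height, centered at the image of $x$, that lies in the rescaled $\Omega$ and is of bounded shape.

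In this section, $w$ is Hölder continuous by [4]. (The bounded right side is handled by comparison with multiples of $u$.) The $C^{2,\beta}$ estimate of [3] and the linear Schauder theory then give

$$C^{-1}I\le D^2u\le CI,\qquad|D^ku|\le C_k\operatorname{dist}(x,\partial\Omega)^{2-k}\quad(k\ge2).\tag{6.1}$$

In adapted coordinates at a boundary point, put

$$q_\mu=\tfrac12(|x'|^2+\mu x_n^2),\qquad E(r)=\min_{\mu\in\mathbf R}\ r^{-2-n/2}\,\|u-q_\mu\|_{L^2(\Omega\cap B_r)}.$$

**Lemma 6.1.** *Given $\epsilon,r_1>0$, there is $r_0>0$ such that at every boundary point, $E(r)\le\epsilon$ for some $r\in[r_0,r_1]$.*

*Proof.* If not, there are solutions and boundary points with $E>\epsilon$ on $[\rho_k,r_1]$, where $\rho_k\to0$. Rescale by $\sqrt{\rho_k}$ and pass to a limit. We obtain a solution $u$ of (1.1) in $\{x_n>0\}$ with $f=0$. It satisfies (6.1), and

$$u(x',0)=\tfrac12|x'|^2,\qquad u_n(x',0)=0,\qquad E(R)\ge\epsilon\ \text{ for all }R>0.$$

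The function $h=d^{-1/2}u_n$ is Lipschitz and comparable to $x_n$. By (2.1) and the equation,

$$Lh=-\tfrac14(1-2\theta)|\nabla\lambda|^2h\le0.\tag{6.2}$$

Let $m=\inf h/x_n>0$. We claim that $h(Re_n)/R\to m$ as $R\to\infty$. Otherwise, for a sequence $R\to\infty$, the nonnegative supersolution $h-mx_n$ is at least $cR$ on $B_{cR}(Re_n)$. Since $L$ is uniformly elliptic, Hopf's barrier gives $h-mx_n\ge c'x_n$ in $B_R\cap\{x_n>0\}$, with $c'$ independent of $R$. This contradicts the definition of $m$.

Now take a limit of $R^{-2}u(Rx)$ as $R\to\infty$. For this limit, $h-mx_n$ is a nonnegative supersolution that vanishes at $e_n$, so it vanishes identically. By (6.2), $d$ is constant. Then $u_n$ is a multiple of $x_n$, and the limit is some $q_\mu$. This contradicts $E\ge\epsilon$. $\square$

Since $U^{ij}$ is divergence free, (1.1) can be written as

$$D_{ij}\,\mathcal F^{ij}(D^2u)=f,\qquad\mathcal F(M)=(\det M)^\theta M^{-1}.\tag{6.3}$$

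For $M>0$ and symmetric $X\ne0$,

$$-\mathcal F'(M)X\cdot X=(\det M)^\theta\big[\operatorname{tr}\big((M^{-1}X)^2\big)-\theta\,(\operatorname{tr}M^{-1}X)^2\big]>0,\tag{6.4}$$

because $n\theta<1$. By (6.1), equation (6.3) is therefore uniformly elliptic. The next lemma uses the linearization argument of partial regularity theory, as in [9].

**Lemma 6.2.** *There are $\epsilon_0>0$ and $\vartheta\in(0,\frac1{16})$ such that, if $E(r)+r^{1/2}\le\epsilon_0$, then*

$$E(\vartheta r)\le\tfrac14\big(E(r)+r^{1/2}\big).$$

*Proof.* Suppose that, for a given $\vartheta$, the conclusion fails along a sequence with $\epsilon_k=E(r_k)+r_k^{1/2}\to0$. Rescale by $r_k$, obtaining $u_k$, $\varphi_k$, $\varrho_k$ and $\Omega_k$. Let $\mu_k$ attain the minimum in $E(r_k)$. We may assume that $\mu_k\to\mu\in[c,C]$. The function

$$\tilde q_k=\varphi_k+\tfrac12\big(\mu_k-D_{nn}\varphi_k(0)\big)(x_n-\varrho_k(x'))^2$$

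has the same value and gradient as $u_k$ on $\partial\Omega_k\cap B_1$. It is within $Cr_k$ of $q_{\mu_k}$ in $C^2(B_1)$.

Let $\eta_k=(u_k-\tilde q_k)/\epsilon_k$, extended by zero outside $\Omega_k$. These functions are bounded in $L^2(B_1)$. By (6.3), for $\zeta\in W_0^{2,2}(\Omega_k\cap B_1)$,

$$\int\mathcal A_kD^2\eta_k\cdot D^2\zeta=O(r_k/\epsilon_k)\,\|\zeta\|_{W^{2,2}}.$$

Here $\mathcal A_k$ is the average of $-\mathcal F'$ along the segment from $D^2\tilde q_k$ to $D^2u_k$. It is bounded and uniformly positive by (6.4). Also $r_k/\epsilon_k\to0$.

Take $\zeta=\chi^4\eta_k$, with $\chi$ a cut-off function, and use interpolation for the first derivatives. This bounds $\eta_k$ in $W^{2,2}(B_{3/4})$. In particular $D^2u_k-D^2\tilde q_k\to0$ in $L^2(\Omega_k\cap B_{3/4})$, so $\mathcal A_k\to-\mathcal F'(D^2q_\mu)$ in measure there.

A subsequence of $\eta_k$ converges strongly in $L^2(B_{3/4})$. The limit $\eta$ solves a constant coefficient elliptic equation of order four in the half ball, with $\eta=D\eta=0$ on $\{x_n=0\}$. By the linear theory [1],

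$$|\eta-c'x_n^2|\le C|x|^3\quad\text{in }B_{1/2}\cap\{x_n>0\}$$

for some bounded constant $c'$. Hence $E(\vartheta r_k)\le(C\vartheta+o(1))\epsilon_k$. This is a contradiction if $\vartheta$ was fixed small enough. $\square$

**Theorem 6.3.** *The estimates (1.3) hold.*

*Proof.* By Lemma 6.1, at each boundary point the hypothesis of Lemma 6.2 holds at some radius $r\ge r_0$. The quantity $E(r)+r^{1/2}$ is then at least halved whenever $r$ is replaced by $\vartheta r$. Hence $E(r)\le Cr^\beta$ for some $\beta>0$.

It follows that at each $z\in\partial\Omega$ there is a quadratic polynomial $\Pi_z$ with

$$\|u-\Pi_z\|_{L^2(\Omega\cap B_r(z))}\le Cr^{2+\beta+n/2}.$$

Comparing two such polynomials gives $|D^2\Pi_z-D^2\Pi_{z'}|\le C|z-z'|^\beta$. Interpolation with (6.1), on balls whose radius is comparable to their distance from the boundary, then bounds $u$ in $C^{2,\beta'}(\overline\Omega)$ for some $\beta'>0$.

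Let $X$ be a smooth vector field tangent to $\partial\Omega$. Then $X(u-\varphi)$ vanishes on $\partial\Omega$ together with its gradient. By (6.3), it solves a linear fourth order equation in divergence form, with coefficients $-\mathcal F'(D^2u)$. The coefficients, and the data of the right side in divergence form, are bounded in $C^{\beta'}$. The Schauder estimate for such equations [1] bounds $X(u-\varphi)$ in $C^{2,\beta'}(\overline\Omega)$.

Repeating the argument bounds all tangential derivatives of $u$ in $C^{2,\beta'}(\overline\Omega)$. In particular, $w|_{\partial\Omega}$ is bounded in every $C^k$. The second order Schauder estimates, applied alternately to $U^{ij}w_{ij}=f$ and to $\det D^2u=w^{-1/(1-\theta)}$, now give (1.3). $\square$

## §7. Proofs of the main theorems

*Proof of Theorem 1.1 (existence).* For $\tau\in[0,1]$, consider (1.1), (1.2) with the data

$$\varphi_\tau=\tfrac12(1-\tau)|x|^2+\tau\varphi,\qquad f_\tau=\tau f.$$

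Let $\mathcal I$ be the set of $\tau$ for which there is a solution in $C^\infty(\overline\Omega)$ with positive definite Hessian. Then $0\in\mathcal I$, with solution $\frac12|x|^2$.

The estimates of Sections 2–6 are uniform in $\tau$. So $\mathcal I$ is closed by Theorem 6.3.

By (6.4), the negative of the linearized operator is coercive on $W_0^{2,2}(\Omega)$. By [1], it is an isomorphism from the functions in $C^{4,\beta}(\overline\Omega)$ with vanishing boundary value and gradient onto $C^\beta(\overline\Omega)$. The implicit function theorem and elliptic regularity show that $\mathcal I$ is open. Hence $1\in\mathcal I$. $\square$

*Proof of Theorem 1.2, and uniqueness.* Let $u$ be any smooth solution with $D^2u>0$ on $\overline\Omega$, and let $\tilde u$ be admissible. Extend $\mathcal F(D^2u)$ from $\overline\Omega$ to a smooth positive definite matrix field on a neighborhood of $\overline\Omega$.

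By (6.4), $M\mapsto(\det M)^\theta$ is strictly concave on positive definite matrices, and its derivative is $\theta\mathcal F$. The singular part of the measure $D^2\tilde u$ is nonnegative, and $\tilde u-u$ vanishes outside $\Omega$. Therefore

$$\begin{aligned}\int_\Omega(\det\partial^2\tilde u)^\theta-\int_\Omega(\det D^2u)^\theta&\le\theta\int_\Omega\mathcal F^{ij}\,(\partial^2\tilde u-D^2u)_{ij}\\&\le\theta\int_{\overline\Omega}\mathcal F^{ij}\,dD_{ij}(\tilde u-u)=\theta\int_\Omega f(\tilde u-u).\end{aligned}$$

Thus $J[\tilde u]\le J[u]$. If equality holds, the singular part vanishes and $\partial^2\tilde u=D^2u$ almost everywhere. Then $\tilde u-u$ is affine and has compact support, so $\tilde u=u$. This proves Theorem 1.2 and the uniqueness in Theorem 1.1. $\square$

*Remark.* The restriction $n\le3$ is used essentially in Lemmas 4.3 and 5.1. For $n=4$, inequality (5.2) already fails at $\sigma=\frac14$, while the construction in Lemma 4.3 gives a smaller constant than it does for $n=3$. So the present auxiliary functions do not reach $n\ge4$. We know of no counterexample in those dimensions.
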